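\documentclass{amsart}

\numberwithin{equation}{section}
\usepackage{amssymb}

\newtheorem{thmm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand\Co{{\mathcal C}}
\newcommand\F{{\mathcal F}}
\newcommand\Or{{\mathcal O}}
\newcommand\C{{\mathbb C}}
\newcommand\E{{\mathbb E}}
\newcommand\N{{\mathbb N}}
\newcommand\R{{\mathbb R}}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\one{\mathbf 1}
\newcommand\Id{\mathbf{Id}}
\newcommand\id{\mathrm{id}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Fix{\operatorname{Fix}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Leb{\operatorname{Leb}}
\newcommand\supp{\operatorname{supp}}

\begin{document}

\title{Dynamical determinants without hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a trace formula for almost every $\Co^r$ volume preserving
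diffeomorphism of an arbitrary closed manifold. Whenever the correlations
have an expansion in Ruelle resonances, the periodic orbits compute the
outermost resonances, with multiplicity. In particular, exponential mixing
almost surely implies the sum rule of Hannay and Ozorio de Almeida with an
exponentially small error. No invariant splitting, coding or functional
space is assumed. The sums omit those orbits which pass exponentially close
to each of their own points a second time.
\end{abstract}
\maketitle

\section{introduction}
Periodic orbit theory predicts that the statistical properties of a chaotic
system can be read from its periodic orbits \cite{HO,chaos}. For uniformly
hyperbolic maps this is a theorem \cite{Ki,Li,LT,BT}. Liverani and Tsujii
\cite{LT} reduce it to a short list of properties of Banach spaces, and
remark that such spaces are hard to come by already in the partially
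hyperbolic case. Our aim is to show that, for typical conservative maps, the
link between periodic orbits and resonances needs neither the spaces nor
hyperbolicity.

Let $X$ be a closed connected smooth Riemannian manifold of dimension
$d\ge2$, with volume $m$, $m(X)=1$. Let $r\ge 2$ be an integer and $T$ a
$\Co^r$ diffeomorphism preserving $m$. For a bounded Borel function
$g:X\to\C$ put
\[
T_gh:=g\cdot h\circ T,\qquad g_n:=\prod_{j=0}^{n-1}g\circ T^j,\qquad
\|g\|:=\sup|g|>0.
\]
The dynamical determinant is $\exp[-\sum_n z^nt_n/n]$, where
\begin{equation}\label{eq:flat}
t_n=\sum_{x\in\Fix T^n}\frac{g_n(x)}{|\det(\Id-D_xT^n)|}.
\end{equation}

Here is the idea. Formally, $t_n$ is the limit as $\ve\to0$ of
\begin{equation}\label{eq:smooth}
\int_X g_n(x)J_\ve(T^nx,x)\,dm(x),
\end{equation}
where $J_\ve$ is the kernel of a mollifier. The correlations of $T$ control
\eqref{eq:smooth} as long as $\ve\ge e^{-cn}$, with $c$ small. Hyperbolicity
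is normally needed to go from there to $\ve=0$. Now \eqref{eq:smooth} is an
average of sums like \eqref{eq:flat}, in which $T^n$ is replaced by
$\tau T^n$ and $\tau$ is a translation of size $\ve$. Suppose that $T$
contains small independent random displacements, localized in balls much
larger than $\ve$. An orbit that visits one of these balls only once cannot
tell $\tau$ from a slight change of the displacement in that ball. So $\tau$
hardly affects the expected value of the sum. On the other hand, each ball
is visited by few of the orbits, so the sum is close to its expected value.
Hence $\tau$ hardly affects the sum itself.

To state the result we need three notions. First, we say that $T_g$ has a
\emph{resonance expansion of type $(k,\sigma)$}, $k\in\N$, $0<\sigma<1$, if
there are a finite dimensional space $V$, a linear map $P:V\to V$ and
continuous linear surjections $a:\Co^k(X)\to V$, $b:\Co^k(X)\to V'$ such that
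\begin{equation}\label{eq:exp}
\Big|\int\psi\cdot T_g^n\vf\,dm-\langle b(\psi),P^na(\vf)\rangle\Big|
\le C(\sigma\|g\|)^n|\vf|_{\Co^k}|\psi|_{\Co^k}
\end{equation}
for all $n,\vf,\psi$. The eigenvalues of $P$ of modulus larger than
$\sigma\|g\|$ are the \emph{Ruelle resonances}.\footnote{Suppose that $T_g$
has essential spectral radius smaller than $\sigma\|g\|$ on a Banach space
which contains $\Co^k$ densely and is embedded in its dual, as in
\cite{GL,BT}. Then \eqref{eq:exp} holds, $P$ being the restriction of $T_g$
to a spectral subspace.} Exponential mixing is the case $g=1$, $V=\C$, $P=1$,
$a=b=m$.

Second, \emph{almost every $T$} means almost every map
$T=\Phi_\omega\circ T_0$. Here $T_0$ is an arbitrary $\Co^r$ volume
preserving diffeomorphism and $\Phi_\omega$ is the random diffeomorphism
constructed in section 2. The law of $\Phi_\omega$ does not depend on $T_0$,
and can be supported in any given $\Co^r$ neighborhood of the identity.

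Third, for $\delta>0$ let $\Fix_\delta T^n$ be the set of $x\in\Fix T^n$ such
that at least one of the $n$ points $x,Tx,\dots,T^{n-1}x$ is at distance more
than $e^{-\delta n}$ from the other $n-1$. We set
\[
d^{\,\delta}_{T,g}(z):=\exp\Big[-\sum_{n\ge1}\frac{z^n}{n}
\sum_{x\in\Fix_\delta T^n}\frac{g_n(x)}{|\det(\Id-D_xT^n)|}\Big].
\]

\begin{thmm}\label{th:main}
Fix $T_0$ and $g$. For every $(k,\sigma)$ there are $\delta_0,c>0$ such that
the following holds for almost every $T$. If $T_1$ and $T_g$ have resonance
expansions of type $(k,\sigma)$, then for each $0<\delta\le\delta_0$
\begin{equation}\label{eq:main}
\sum_{x\in\Fix_\delta T^n}\frac{g_n(x)}{|\det(\Id-D_xT^n)|}
=\Tr P^n+\Or\big(\|g\|^ne^{-c\delta n}\big),
\end{equation}
where $P$ is the map associated to $T_g$. Consequently
$d^{\,\delta}_{T,g}$ has a holomorphic continuation to the disk
$|z|<e^{c\delta}\|g\|^{-1}$, and its zeros there are exactly the inverses of
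the Ruelle resonances, counted with algebraic multiplicity.
\end{thmm}

The constants do not depend on $P$, and $T$ need not be mixing. Thus
resonances close to the circle $|z|=\|g\|$ are all detected, and not only the
leading one. For $g=1$ we can also say where the periodic points are.

\begin{thmm}\label{th:sum}
For almost every $T$ the following holds. If $T$ is exponentially mixing,
then for each small $\delta>0$ there are $C,\kappa>0$ such that, for all $n$
and all Lipschitz $\vf$,
\[
\Big|\sum_{x\in\Fix_\delta T^n}\frac{\vf(x)}{|\det(\Id-D_xT^n)|}
-\int\vf\,dm\Big|\le Ce^{-\kappa n}|\vf|_{\mathrm{Lip}}.
\]
In particular, for $n$ large the points of least period $n$ are
exponentially dense in $X$, and hence exponentially many.
\end{thmm}

An exceptional set cannot be avoided. The time $t$ map of the geodesic flow
of a closed hyperbolic surface is exponentially mixing, and for all but
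countably many $t$ it has no periodic point. On the other hand, exponential
mixing holds on open sets of maps that are not Anosov. By \cite{Ya} it holds
for accessible conservative $\Co^2$ partially hyperbolic maps with one
dimensional center and nonzero center exponent, such as those of \cite{SW}.

The earlier results known to us beyond uniform hyperbolicity rest on the
structure of a particular class. Keller and Nowicki \cite{KN} treat
Collet--Eckmann maps of the interval. Gossart \cite{Go} studies the
statistics of flat traces of random circle extensions of Anosov maps. Liao
and Tong \cite{LiT} continue the zeta function counting the periodic points
of a smooth surface diffeomorphism whose exponents are bounded away from
zero. For arbitrary conservative maps, exponential mixing is known to imply
the Bernoulli property \cite{DKR}, but we know of no earlier trace formula in
this generality.

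Several ingredients are borrowed. Mollifying the trace at an exponentially
small scale comes from \cite{Li}, and splitting the time into two halves from
\cite{LT}. Random perturbations, and the distinction between simple and
recurrent periodic orbits, are central in the work of Kaloshin and Hunt
\cite{KH}, who obtain upper bounds on the number of periodic points. The fact
that fast mixing forces expansion is used in \cite{DKR,BR}. The main new step
is the law of large numbers for periodic orbits, Lemma \ref{lem:cycles}.

The result has limitations. The disk is small, $r$ is finite, and the
invariance of the volume is used throughout. More importantly, we do not
prove \eqref{eq:main} for the full sum \eqref{eq:flat}. The orbits that we
omit, which include the repetitions of shorter ones, have exponentially
small mass in \eqref{eq:smooth} (Lemma \ref{lem:returns}). However, we cannot
exclude that some of them are so degenerate as to dominate \eqref{eq:flat}.

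\section{Basic definitions}
For each $p\in X$ fix a chart centered at $p$, in which $m$ is the Lebesgue
measure and whose derivative at $p$ is an isometry. We take these charts with
uniform size and uniform bounds on the derivatives, and we use them without
further notice.

A \emph{scale} is a number $\rho=2^{-j}$, $j\ge j_0$, where $j_0$ is large.
For each scale choose a maximal $\rho$-separated subset of $X$. A
\emph{site} $u$ is a scale $\rho$ together with a point $p_u$ of this subset.
There are at most $C\rho^{-d}$ sites of scale $\rho$. We attach to them a
Borel partition of $X$ into sets $Q_u\subset B(p_u,\rho)$, and the balls
$B_u:=B(p_u,9\rho)$, which have bounded overlap.

Given a small $\omega_u=(A,v)\in\mathfrak{sl}_d(\R)\times\R^d$, let $\phi_u$
be a volume preserving diffeomorphism, depending smoothly on $\omega_u$, with
\[
\phi_u(x)=e^Ax+v\ \text{ on }B(p_u,4\rho),\qquad
\phi_u=\id\ \text{ outside }B(p_u,8\rho),
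\]
and at $\Co^r$ distance at most $C\rho^{-r}|\omega_u|$ from the
identity.\footnote{A divergence free field $Y$, homogeneous of degree $l$,
satisfies $Y_i=\sum_j\partial_j\psi_{ij}$ with
$\psi_{ij}=(Y_ix_j-Y_jx_i)/(d-1+l)$. Cut off $\psi$ at scale $\rho$, for $Y=Ax$
and for $Y=v$, and compose the two time one maps.} We take all the $A$'s and
$v$'s independent. Each of them is $\rho^{r+d+2}$ times a random vector with
a fixed smooth density supported in the unit ball. Enumerate the sites by
decreasing scale and set
\[
\Phi_\omega:=\lim_{N\to\infty}\phi_{u_N}\circ\dots\circ\phi_{u_1},\qquad
T:=\Phi_\omega\circ T_0 .
\]
The $\Co^r$ distances of the $\phi_u$ from the identity, summed over all
sites of scale at most $\rho$, give $\Or(\rho^2)$. So the limit exists in
$\Co^r$, and the sites of scale at most $\rho$ together move points by less
than $\rho/10$. Let $\Lambda\ge2$ bound the Lipschitz constants of all the
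maps $T^{\pm1}$.

For each site we can write
\[
T=\Psi_u\circ\phi_u\circ S_u ,
\]
where $\Psi_u$ and $S_u$ depend only on the remaining variables, which we
denote by $\omega^u$. We write $\E$ for the expectation, and $\E_u$ for the
integral in $\omega_u$ alone.

A \emph{kick} is a volume preserving diffeomorphism $\tau$ in a fixed small
$\Co^2$ neighborhood of the identity. Its size is
$|\tau|:=\sup_x\dist(\tau x,x)$. If $u$ has scale $\rho$ and
$|\tau|\le\rho/10$, then
\begin{equation}\label{eq:local}
\begin{split}
\tau Tx\notin B_u\ &\Longrightarrow\ \text{the germ of $T$ at $x$ is the same
for all $\omega_u$};\\
\tau Tx\in B(p_u,3\rho)\ &\Longrightarrow\ S_ux\in B(p_u,4\rho).
\end{split}
\end{equation}
A \emph{$\tau$-cycle} of length $n$ is a point $x$ with $\tau T^nx=x$ and
$\det(\Id-D_x(\tau T^n))\neq0$. Its \emph{weight} is
\[
w(x):=|\det(\Id-D_x(\tau T^n))|^{-1}.
\]
We identify it with the sequence $x_j=T^jx$, $0\le j<n$, and read the indices
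modulo $n$.

Finally we define the mollifier. Let $\{\chi_\alpha\}$ be a finite smooth
partition of unity subordinate to volume preserving charts. For small
$y\in\R^d$ let $\tau_{\alpha,y}$ be a kick of size $\Or(|y|)$, smooth in $y$,
which is the translation by $y$ near $\supp\chi_\alpha$. Let
$\theta_\ve(y)=\ve^{-d}\theta(y/\ve)$, where $\theta$ is a smooth probability
density in the unit ball, and put
\[
J_\ve(x,x'):=\sum_\alpha\chi_\alpha(x')\,\theta_\ve(x'-x),
\]
each difference being taken in its own chart. This kernel vanishes if
$\dist(x,x')>C\ve$, and
\[
J_\ve\ge0,\qquad |J_\ve|_{\Co^l}\le C_l\,\ve^{-d-l},\qquad
\int J_\ve(x,x')\,dm(x)=1 .
\]
For $I\subset\{1,\dots,n\}$ let $\nu_{I,\ve}$ be the following measure on the
sequences $(x_0,\dots,x_n)$. The point $x_0$ is integrated against $m$. If
$j\notin I$ then $x_j=Tx_{j-1}$, and if $j\in I$ then $x_j$ is integrated
against $J_\ve(Tx_{j-1},x_j)\,dm(x_j)$. It has total mass one. We write $\nu$
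when $I$ is empty.

\section{The properties of a typical map}
We isolate here all that we need from the random construction. No mixing is
assumed in this section.

Given $n$, a scale is \emph{admissible} if $e^{-n}\le\rho\le e^{-\sqrt n}$.
We set
\[
\Gamma:=\rho^{-L},\qquad \ve(\rho):=\rho^{L_1},
\]
where the integers $L,L_1$ will be chosen below. A sequence is
\emph{$\rho$-simple} if its terms are at mutual distance more than $20\rho$.
A point $x$ is $\rho$-simple if $x,Tx,\dots,T^{n-1}x$ is. It is
\emph{$\rho$-regular} if, in addition, each interval of length
$\lfloor n/4\rfloor$ with integer endpoints in $[0,n-1]$ contains two times
$i<j$ with
\begin{equation}\label{eq:window}
\|D_{T^ix}T^{j-i}\|\ge\Gamma^2 .
\end{equation}
For each $n$ and each admissible $\rho$, let $\F_{n,\rho}$ be a family of at
most $\rho^{-1/2}$ Borel functions $F(x_0,\dots,x_n)$, with $|F|\le1$, chosen
independently of $\omega$. The properties are the following.

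\begin{itemize}
\item[{\bf (P1)}] For every $n$, $\det(\Id-D_xT^n)\ne0$ at all the points of
least period $n$.
\end{itemize}
The other three are required for $n$ large, $\rho$ admissible,
$\ve=\ve(\rho)$ and $F\in\F_{n,\rho}$.
\begin{itemize}
\item[{\bf (P2)}] If $F$ does not depend on $x_n$ then, evaluating $F$ along
the orbit of $x$,
\[
\Big|\sum_{\substack{x\in\Fix T^n\\ \rho\text{-regular}}}F\,w(x)-
\int_{\rho\text{-regular}}F\,J_\ve(T^nx,x)\,dm(x)\Big|\le\rho .
\]
\item[{\bf (P3)}] If $I$ has at most two elements, then
\[
\Big|\int_{\rho\text{-simple}}F\,d\nu_{I,\ve}-
\int_{\rho\text{-simple}}F\,d\nu\Big|\le\rho .
\]
\item[{\bf (P4)}] Let $\rho_0$ be admissible. Consider the $x\in\Fix T^n$
which are not $\rho$-simple, but such that one of $x_0,\dots,x_{n-1}$ is at
distance more than $20\rho_0$ from the others. Their total weight is at most
\[
\rho_0^{-L_2}\,m\{x\in X:\ x\text{ is not $\rho$-simple}\}.
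\]
\end{itemize}

\begin{prop}\label{prop:typical}
There are $L,L_1,L_2$, depending only on $d$ and $r$, such that almost every
$T$ satisfies {\bf (P1)}--{\bf (P4)}.
\end{prop}

In the rest of the section $\rho^{-C}$ denotes a power whose exponent depends
only on $d$ and $r$, and \emph{not} on $L$. Since $\rho\le e^{-\sqrt n}$ and
$n$ is large, it absorbs constants, powers of $n$ and the number of sites of
scale $\rho$. We begin with a fact about matrices.

\begin{lem}\label{lem:det}
There are $C,\beta>0$ such that, for all real $d\times d$ matrices $M_1,M_2$
of determinant $\pm1$ and all $t>0$,
\[
\Leb\big\{(A,A'):\ |\det(\Id-e^AM_2e^{A'}M_1)|<t\|M_1\|\big\}\le Ct^\beta ,
\]
where $A,A'$ range over the unit ball of $\mathfrak{sl}_d(\R)$. Moreover
$\det(\Id-e^AM_1)\ne0$ for almost every $A$.
\end{lem}
\begin{proof}
The determinant is $\sum_l(-1)^l\Tr\wedge^l(e^AM_2e^{A'}M_1)$. The terms
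$l=0,d$ are constant. The others are combinations of matrix coefficients of
the representations $\wedge^l\otimes\wedge^l$ of $SL_d\times SL_d$, which are
irreducible, nontrivial and pairwise inequivalent. So the determinant belongs
to a fixed finite dimensional space of analytic functions, and its norm there
is at least a constant times the norm of the term $l=1$. As $SL_d$ spans all
matrices, the latter is comparable to $\|M_1\|\|M_2\|\ge\|M_1\|$.

A function $f$ of norm one in this space has, at each point, a nonzero
directional derivative of some order. By compactness the order is at most
some $D$, and the derivative is bounded from below on a ball of uniform
radius. On a line, $|f^{(j)}|\ge c$ implies
$\Leb\{|f|<t\}\le C(t/c)^{1/j}$. By Fubini's theorem we get the estimate with
$\beta=1/D$. The same decomposition shows that the analytic function
$\det(\Id-e^AM_1)$ is not identically zero.
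\end{proof}

Our basic operation is \emph{cutting a cycle} at a time $l$ and a site $u$,
say of scale $s\ge10|\tau|$. Consider the $\tau$-cycles with
$x_l\in B(p_u,3s)$ whose other points avoid $B_u$. Let
$\xi=\phi_uS_ux_{l-1}$, that is, $\xi=\Psi_u^{-1}x_l$ if $l\ne0$ and
$\xi=\Psi_u^{-1}\tau^{-1}x_0$ if $l=0$. By \eqref{eq:local}, the points
$x_l,x_{l+1},\dots,x_{l+n-1}$ and
\[
H(\xi):=S_ux_{l+n-1}
\]
can be computed from $\xi$ with $\omega_u$ set to zero. They are thus the
images of $\xi$ under volume preserving maps that depend only on $\omega^u$.
The sequence closes up exactly when $\phi_uH(\xi)=\xi$, that is when
\[
H(\xi)\in B(p_u,4s)\qquad\text{and}\qquad v=\xi-e^AH(\xi).
\]
In that case $w=|\det(\Id-e^AD_\xi H)|^{-1}$, which is the inverse of the
Jacobian of $\xi\mapsto v$. Let $h_u$ be the density of $v$. By the area
formula and the last claim of Lemma \ref{lem:det}, for every bounded Borel
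function $G$,
\begin{equation}\label{eq:cut}
\E_u\sum G(\xi,A)\,w=\int\E_A\big[G(\xi,A)\,h_u(\xi-e^AH(\xi))\big]\,d\xi .
\end{equation}
The integral is over those $\xi$ for which $H(\xi)\in B(p_u,4s)$ and the
sequence meets $B_u$ as prescribed. This is a Kac--Rice formula. If $G$ does
not depend on $A$, the integrand is $G(\xi)q_u(H(\xi),\xi)$, where
$q_u(\eta,\cdot)$ is the density of the random point $\phi_u(\eta)$ in the
relevant region. The functions $h_u$, $q_u$ and $\nabla_\xi q_u$ are bounded
by $s^{-C}$. Cutting at the time $0$ and summing over the sites of scale
$\rho$, we get in particular
\begin{equation}\label{eq:first}
\E\sum_{\rho\text{-simple $\tau$-cycles}}w\le\rho^{-C}.
\end{equation}

We use the sites of scale $\rho$ for crude bounds of this kind. The law of
large numbers will come from the much smaller scale
\[
\rho':=\Gamma^{-4}.
\]
Assume from now on that $|\tau|\le\rho'/10$. Call a $\tau$-cycle \emph{good}
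if it is $\rho$-regular and $w\le\Gamma^{-1}$.

\begin{lem}\label{lem:bad}
The expected total weight of the $\rho$-regular $\tau$-cycles that are not
good is at most $\rho^{-C}\Gamma^{-\beta}$.
\end{lem}
\begin{proof}
At the cost of a factor $\rho^{-C}$ we may fix two times $i<j$ as in
\eqref{eq:window}, and the sites $u,u'$ of scale $\rho$ with $x_i\in Q_u$,
$x_j\in Q_{u'}$. Each of $B_u$, $B_{u'}$ is visited only once. Freeze all the
variables except $\omega_u=(A,v)$ and $\omega_{u'}=(A',v')$, and apply
\eqref{eq:cut} at the time $i$.

The point $\eta=S_{u'}x_{j-1}$ depends on $\xi$ alone. Its derivative $M_1$
with respect to $\xi$ satisfies $\|M_1\|\ge C^{-1}\Gamma^2$. For fixed $\xi$,
replace the variable $v'$ by $\eta'=e^{A'}\eta+v'$. The triple $(A,A',\eta')$
has density at most $\rho^{-C}$. The rest of the sequence, and the derivative
$M_2$ of $\eta'\mapsto H(\xi)$, depend on $\eta'$ alone. Since
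$w^{-1}=|\det(\Id-e^AM_2e^{A'}M_1)|$, it is enough to integrate in $(A,A')$,
using Lemma \ref{lem:det} with $t=C\Gamma^{-1}$.
\end{proof}

Two cycles, possibly equal, \emph{collide} if a point of the first is within
$20\rho'$ of a point of the second.

\begin{lem}\label{lem:pairs}
Summing over the pairs of good $\tau$-cycles that collide,
\[
\E\sum w(x)w(x')\le\rho^{-C}\Gamma^{-1}.
\]
\end{lem}
\begin{proof}
Consider first the pairs for which some $x_j$ is at distance more than
$\rho/\Lambda$ from all the points of $x'$. Take the largest scale not
exceeding $\rho/(10\Lambda)$, and fix $j$ and the site $u$ of this scale with
$x_j\in Q_u$. Then $x'$ avoids $B_u$. The good cycles that avoid $B_u$, and
their weights, are determined by $\omega^u$. Given one of them, cut $x$ at
the time $j$. By volume preservation, the $\xi$ that lead to a collision have
measure at most $Cn^2\rho'^d$. By \eqref{eq:cut} and \eqref{eq:first}, these
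pairs contribute at most $\rho^{-C}\rho'^d$.

For the other pairs each $x_j$ is within $\rho/\Lambda$ of some $x'_{l(j)}$.
Then $x_{j+1}$ is within $2\rho$ of $x'_{l(j)+1}$. As $x'$ is $\rho$-simple,
$l(j+1)=l(j)+1$. So there is $l$ with
\[
s:=\max_j\dist(x_j,x'_{j+l})\le\rho/\Lambda ,
\]
and we may fix $l$.

At a good cycle the inverse of $\Id-D(\tau T^n)$ is at most exponentially
large in $n$, and so is the second derivative of $\tau T^n$ everywhere. Hence
the initial points of distinct good cycles are more than $2e^{-C_1n}$ apart,
for some constant $C_1$. For each $x$ there is therefore at most one $x'$
with $s\le e^{-C_1n}$. Its weight is at most $\Gamma^{-1}$, so by
\eqref{eq:first} these pairs contribute at most $\rho^{-C}\Gamma^{-1}$.

We are left with $\Or(n)$ dyadic ranges $t/2<s\le t$. Fix $t$, a time $j$ at
which the maximum is attained, and the site $u$ of scale $\rho$ with
$x_{j+1}\in Q_u$. Then $x'_{j+1+l}\in B(p_u,3\rho)$, so both cycles can be
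cut at $u$. The pair becomes a zero of
\[
\Theta(\xi,\xi'):=\big(\xi-e^AH(\xi)-v,\ \xi'-e^AH'(\xi')-v\big),
\]
and $w(x)w(x')=|\det D\Theta|^{-1}$ there. Moreover
$|H(\xi)-H'(\xi')|>C^{-1}t$. Since $d\ge2$, the map $A\mapsto e^Az$ is a
submersion near $A=0$, uniformly over unit vectors $z$. So, where the last
inequality holds, the random vector $\Theta(\xi,\xi')$ has density at most
$\rho^{-C}t^{-d}$.

The sum of $|\det D\Theta|^{-1}$ over the nondegenerate zeros in an open set
$O$ is at most
\[
\liminf_{\epsilon\to0}\
\frac{\Leb(O\cap\{|\Theta|<\epsilon\})}{\Leb\{z\in\R^{2d}:|z|<\epsilon\}}.
\]
By Fatou's lemma and outer regularity, our pairs contribute to $\E_u$ at most
$\rho^{-C}t^{-d}\Leb(O)$, for any Borel set $O$ that depends only on
$\omega^u$ and contains all of them. It thus suffices to show that, given
$\omega^u$ and $\xi$, the point $\xi'$ is confined to a set of measure at
most $Cn^2\Gamma^{-1}t^d$.

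If $t\ge\Gamma\rho'$ this follows from the collision, which confines $\xi'$
to a set of measure $Cn^2\rho'^d$. Suppose $t<\Gamma\rho'=\Gamma^{-3}$. Remove
from the cyclic time the step of the cut, and the two steps at which $x$ and
$x'$ are kicked. There remain $\lfloor n/4\rfloor$ consecutive steps along
which both sequences are orbits of $T$ and are not affected by $\omega_u$.
Among these, choose a minimal interval $[i,i']$ on which $x$ satisfies
\eqref{eq:window}. On all its subintervals the derivative has norm at most
$\Lambda\Gamma^2$. The vectors $\zeta_h=\exp_{x_h}^{-1}(x'_{h+l})$ satisfy
$|\zeta_h|\le t$ and $\zeta_{h+1}=D_{x_h}T\,\zeta_h+\Or(t^2)$. Hence
\[
|D_{x_i}T^{i'-i}\zeta_i|\le t+Cn\Gamma^2t^2\le Ct .
\]
So $\zeta_i$ lies in the intersection of a ball of radius $t$ with a slab of
width $Ct\Gamma^{-2}$. As $\xi'\mapsto x'_{i+l}$ preserves the volume, $\xi'$
is confined to a set of measure $C\Gamma^{-2}t^d$.
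\end{proof}

We shall use the Efron--Stein inequality \cite{St}. If $Z$ is a square
integrable function of finitely many independent variables, and $Z^u$ is
obtained by replacing the $u$-th variable with an independent copy, then the
variance of $Z$ is at most $\frac12\sum_u\E|Z-Z^u|^2$. Let $\E'$ denote the
integral over the variables of scale $\rho'$, the others being frozen.

\begin{lem}\label{lem:cycles}
Let $F(x_0,\dots,x_{n-1})$ be Borel, $|F|\le1$, and let $Z(\tau)$ be the sum
of $Fw$ over the $\rho$-regular $\tau$-cycles. If $L$, and then $L_1$, are
large enough and $|\tau|\le\rho^{L_1-1}$, then
\[
\E|Z(\tau)-Z(\id)|\le\rho^2 .
\]
\end{lem}
\begin{proof}
Let $Z_0$ be the part of $Z(\tau)$ that comes from good cycles. It is
bounded, since these are uniformly separated. For a site $u$ of scale $\rho'$
let $W_u$ be the total weight of the good cycles that meet $B_u$. By
\eqref{eq:local}, changing $\omega_u$ does not affect the cycles that avoid
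$B_u$, so $|Z_0-Z_0^u|\le W_u+W_u^u$. Two cycles that meet $B_u$ collide, and
each cycle meets at most $Cn$ of these balls. Lemma \ref{lem:pairs} gives
\[
\E|Z_0-\E'Z_0|^2\le2\sum_u\E W_u^2\le\rho^{-C}\Gamma^{-1}.
\]
Together with Lemma \ref{lem:bad}, this yields
\begin{equation}\label{eq:conc}
\E|Z(\tau)-\E'Z(\tau)|\le\rho^{-C}(\Gamma^{-1/2}+\Gamma^{-\beta})\le\rho^3
\end{equation}
for $L$ large. We fix such an $L\ge2$.

To compute $\E'Z(\tau)$, split the cycles according to the site $u$ of scale
$\rho'$ with $x_0\in Q_u$, and cut at the time $0$. For $x\in Q_u$, whether
$x$ is $\rho$-regular depends neither on $\omega_u$ nor on $\tau$. If it is,
the same is true of $x_0,\dots,x_{n-1}$. By \eqref{eq:cut}, the integral in
$\omega_u$ of the part of $Z(\tau)$ with $x_0\in Q_u$ is
\[
\int_{Q_u}\one_{\rho\text{-regular}}\,F\;
q_u\big(S_ux_{n-1},\Psi_u^{-1}\tau^{-1}x\big)\,dm(x).
\]
The kick appears only in the second argument of $q_u$. Therefore
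\[
|\E'Z(\tau)-\E'Z(\id)|\le\rho'^{-C}|\tau|\le\rho^3
\]
for $L_1$ large. We conclude by \eqref{eq:conc}, applied to $\tau$ and to
$\id$.
\end{proof}

The same mechanism works for orbits that are not closed, and there it is much
easier.

\begin{lem}\label{lem:paths}
Let $\tau_1,\dots,\tau_n$ be kicks of size at most $\rho^{L_1-1}$, and let
$x_j=\tau_jTx_{j-1}$. For a Borel function $F(x_0,\dots,x_n)$, $|F|\le1$, let
$Y(\tau)$ be the integral of $F$ against $dm(x_0)$ over the $\rho$-simple
sequences. If $L_1$ is large enough, $\E|Y(\tau)-Y(\id)|\le\rho^2$.
\end{lem}
\begin{proof}
For a site $u$ of scale $\rho'$, the $x_0$ whose sequence meets $B_u$ have
measure at most $Cn\rho'^d$. So $|Y-Y^u|\le Cn\rho'^d$, and
$\E|Y-\E'Y|^2\le Cn^2\rho'^d\le\rho^6$.

To compare the averages we remove the kicks one at a time. Consider $\tau_l$,
and the $\rho$-simple sequences with $x_l\in Q_u$. By \eqref{eq:local} such a
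sequence is determined by $x_0$, $x_l$ and $\omega^u$, independently of
$\tau_l$. The integral in $\omega_u$ of their contribution is
\[
\int_X\int_{Q_u}\one_{\rho\text{-simple}}\,F\;
q_u\big(S_ux_{l-1},\Psi_u^{-1}\tau_l^{-1}x_l\big)\,dm(x_l)\,dm(x_0).
\]
Hence replacing $\tau_l$ by the identity changes $\E'Y$ by at most
$\rho'^{-C}|\tau_l|\le\rho^4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:typical}]
A point of least period $n$ is $s$-simple for some scale $s$, so it can be
cut at a site of that scale. If it is degenerate, $v$ is a critical value of
$\xi\mapsto\xi-e^AH(\xi)$. By Sard's theorem this has probability zero, which
proves {\bf (P1)}.

For {\bf (P2)} apply Lemma \ref{lem:cycles} to $\chi_\alpha(x_0)F$ and
$\tau_{\alpha,y}$, integrate against $\theta_\ve(y)dy$ and sum over $\alpha$.
The terms $Z(\id)$ add up to the sum in {\bf (P2)}. The
$\tau_{\alpha,y}$-cycles in $\supp\chi_\alpha$ are the regular solutions of
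$x-T^nx=y$. So, by the area formula, the terms $Z(\tau_{\alpha,y})$ add up to
the integral in {\bf (P2)}, except that the critical points of the maps
$x\mapsto x-T^nx$ are left out.

These critical points almost surely do not contribute. Indeed, fix $x$ and
consider the event that $x$ is $\rho$-simple, $\dist(T^nx,x)\le C\ve$ and
$Tx\in Q_u$, with $u$ of scale $\rho$. Then $T^2x,\dots,T^nx$ avoid $B_u$.
After the change of variables made in Lemma \ref{lem:bad}, the Jacobian reads
$\det(\Id-M_2e^AM_1)$ with $M_1,M_2$ independent of $A$. It is nonzero almost
surely by Lemma \ref{lem:det}, and Fubini's theorem applies.

Thus the left hand side of {\bf (P2)} has expectation $\Or(\rho^2)$. The same
holds for {\bf (P3)}, by Lemma \ref{lem:paths} with kicks $\tau_{\alpha,y}$
and factors $\chi_\alpha(x_j)$ at the times $j\in I$. By Markov's inequality,
for given $n$ and $\rho$ one of these two properties fails with probability
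at most $Cn^2\rho^{1/2}$. This is summable over $n$ and over the admissible
$\rho$, so we can use the Borel--Cantelli lemma.

In {\bf (P4)}, at the cost of a factor $n$, we may assume that the isolated
point is $x_0$. For a site $u$ of scale $\rho_0$ let $O_u$ be the set of the
$x\in Q_u$ which are not $\rho$-simple and such that $Tx,\dots,T^{n-1}x$ avoid
$B_u$. It depends only on $\omega^u$. By \eqref{eq:cut}, the total weight $W$
of $O_u\cap\Fix T^n$ satisfies $\E_uW\le\rho_0^{-C}m(O_u)$. So
$W\le\rho_0^{-C-d-1}m(O_u)$ except with probability $\rho_0^{d+1}$. These
probabilities are summable over $u,\rho,\rho_0$ and $n$. Since the sets $O_u$
are disjoint, {\bf (P4)} follows.
\end{proof}

\section{The proof}
We may assume $\|g\|=1$. Fix a sequence of smooth functions, bounded by one,
whose span is dense in every $\Co^k(X)$. For each scale fix a partition of
$X$ into at most $\rho^{-1/4}$ Borel sets of diameter $\Or(\rho^{1/(4d)})$. We
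let $\F_{n,\rho}$ consist of the following functions:
\begin{itemize}
\item $1$, $\prod_{j<n}g(x_j)$, and $\one_U(x_0)$ for $U$ in the partition;
\item $\psi(x_0)\vf(x_n)\prod_{j<n}g(x_j)$, for $\psi,\vf$ among the first $n$
terms of the sequence;
\item $C^{-1}\ve(s)^dJ_{\ve(s)}(x_n,x_0)\one_{\{\dist(x_i,x_j)\le20s\}}$, for
$s$ admissible and $0\le i<j<n$.
\end{itemize}
For $n$ large there are fewer than $\rho^{-1/2}$ of them.

Let $T$ satisfy {\bf (P1)}--{\bf (P4)} and the hypotheses of Theorem
\ref{th:main}. From here on the argument is deterministic. Multiplicative
constants may depend on $T$, but exponents depend only on $d,r,\Lambda,k$ and
$\sigma$. We take $n$ large and
\begin{equation}\label{eq:range}
e^{-\delta_1n}\le\rho\le e^{-\sqrt n},\qquad \ve=\ve(\rho),
\end{equation}
where $\delta_1>0$ will be decreased finitely many times.

\begin{lem}\label{lem:kernel}
There is $K$ such that, for all $x,y\in X$, all small $s$ and all
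$t\ge K\log(1/s)$,
\[
m\big(B(x,s)\cap T^{-t}B(y,s)\big)\le Cs^{2d}.
\]
\end{lem}
\begin{proof}
We use \eqref{eq:exp} for the weight $1$. Let $\psi,\vf\ge0$ be smooth
functions, at least one on the two balls, with integral $\Or(s^d)$ and $\Co^k$
norm $\Or(s^{-k})$. Write $t=t_1+t_2$ with $t_1=\lfloor t/2\rfloor$, and choose
$K$ so that $\sigma^{t_1}\le Cs^{2k+2d}$. There are fixed functions $\psi_i$
such that the $b(\psi_i)$ form a basis of $V'$. Then
\[
|\langle b(\psi_i),P^{t_2}a(\vf)\rangle|\le
\sup|\psi_i|\int\vf\,dm+C\sigma^{t_2}s^{-k}\le Cs^d ,
\]
so $P^{t_2}a(\vf)=\Or(s^d)$. In the same way $b(\psi)\circ P^{t_1}=\Or(s^d)$.
One more application of \eqref{eq:exp} gives
$\int\psi\cdot\vf\circ T^t\,dm\le Cs^{2d}$.
\end{proof}

\begin{lem}\label{lem:simple}
There is $\gamma\in(0,1/2]$ such that
\[
m\{x:\ \dist(T^tx,x)\le s\}\le Cs^\gamma\qquad\text{for all }t\ge1,\ s>0 .
\]
Moreover, in the range \eqref{eq:range} every $\rho$-simple point is
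$\rho$-regular.
\end{lem}
\begin{proof}
Let $s$ be small and $t_1=\log(1/s)/(4\log\Lambda)$. If $t\ge t_1$ put $t'=t$.
Otherwise let $t'$ be a multiple of $t$ in $[t_1,2t_1]$. In both cases
$\dist(T^tx,x)\le s$ implies
\[
\dist(T^{t'}x,x)\le\Lambda^{2t_1}s=s^{1/2}.
\]
Let $\gamma=\min\{1/2,\,1/(4K\log\Lambda)\}$, so that
$t'\ge K\log(s^{-\gamma})$. Cover $X$ by $Cs^{-\gamma d}$ balls of radius
$s^\gamma$, and apply Lemma \ref{lem:kernel} to the doubled balls. This gives
the bound $Cs^{\gamma d}$.

Next, suppose that \eqref{eq:window} fails for all $0\le i<j\le t$ along the
orbit of some point $x$, where $t=\lfloor n/4\rfloor$. By Taylor's formula and
induction on $j\le t$,
\[
T^jB(x,\Gamma^{-6})\subset B(T^jx,2\Gamma^{-4}).
\]
Indeed the linear term is at most $\Gamma^{-4}$, and the quadratic terms add
up to $\Or(n\Gamma^{-6})$. If $\delta_1$ is small then $t\ge4K\log\Gamma$, and
Lemma \ref{lem:kernel} gives $\Gamma^{-6d}\le C\Gamma^{-8d}$. This is false
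for $n$ large.
\end{proof}

Let $s$ be any admissible scale. By the lemma, the sequences that are not
$s$-simple have $\nu$-measure $\Or(n^2s^\gamma)$. Using {\bf (P3)} first for
the function $1$, and then for $F\in\F_{n,s}$, we find
\begin{equation}\label{eq:kick}
\nu_{I,\ve(s)}(\text{not $s$-simple})+
\Big|\int F\,d\nu_{I,\ve(s)}-\int F\,d\nu\Big|\le Cn^2s^\gamma .
\end{equation}
We can now show that close returns remain rare among the orbits that almost
close up at the time $n$. This involves four different times, so it is not a
direct consequence of \eqref{eq:exp}.

\begin{lem}\label{lem:returns}
In the range \eqref{eq:range},
\[
\int_{\text{\rm not $\rho$-simple}}J_\ve(T^nx,x)\,dm(x)\le Cn^4\rho^\gamma .
\]
\end{lem}
\begin{proof}
Fix $0\le i<j<n$ and let
$R=J_\ve(x_n,x_0)\one_{\{\dist(x_i,x_j)\le20\rho\}}$. We have to show that
$\int R\,d\nu\le Cn^2\rho^\gamma$. Let $s$ be a fixed integer power of $\rho$
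with $s^\gamma\le\ve^d\rho$, and put $\ve'=\ve(s)$ and
$t_0=\lceil K\log(1/\ve')\rceil$. If $\delta_1$ is small, $s$ is admissible and
$t_0<n/4$. By \eqref{eq:kick} we may replace $\nu$ by any $\nu_{I,\ve'}$ with
$I=\{l,l'\}$, making an error $\Or(n^2\rho)$.

If $l'-l\ge t_0$, Lemma \ref{lem:kernel} gives
\[
\int J_{\ve'}(y,z)\,J_{\ve'}(T^{l'-l}z,y')\,dm(z)\le C
\qquad\text{for all }y,y'.
\]
So under $\nu_{I,\ve'}$ the law of $(x_0,x_{l'})$ is at most $C\,m\otimes m$.
The points before the time $l$ are iterates of $x_0$, and those after the
time $l'$ are iterates of $x_{l'}$.

If $n-j>t_0$ take $I=\{j+1,n\}$ and integrate first in $x_n$. If $i>t_0$ take
$I=\{1,i\}$ and integrate first in $x_0$. In both cases
\[
\int R\,d\nu_{I,\ve'}\le C\,m\{x:\ \dist(T^{j-i}x,x)\le20\rho\}\le C\rho^\gamma .
\]
In the remaining case $j-i>t_0$, and we take $I=\{i+1,j\}$. Then
\[
\int R\,d\nu_{I,\ve'}\le C\iint J_\ve(T^{n-j}x',x)\,
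\one_{\{\dist(T^ix,x')\le20\rho\}}\,dm(x)\,dm(x').
\]
The last integral is the $\nu_{\{n-j\},\ve}$-measure of the sequences with
$\dist(x_{n-j+i},x_0)\le20\rho$. These are not $\rho$-simple, so
\eqref{eq:kick}, now at the scale $\rho$, bounds it by $Cn^2\rho^\gamma$.
\end{proof}

\begin{lem}\label{lem:trace}
In the range \eqref{eq:range},
\[
\int g_n(x)J_\ve(T^nx,x)\,dm(x)=\Tr P^n+\Or(n^2\rho^\gamma).
\]
\end{lem}
\begin{proof}
Expanding in Fourier series in local charts, we can write
\begin{equation}\label{eq:tensor}
J_\ve(x,x')=\sum_ie_i(x)f_i(x'),\qquad
\sum_i|e_i|_{\Co^k}|f_i|_{\Co^k}\le C\ve^{-N},
\end{equation}
with $N=N(d,k)$. If $\delta_1$ is small, $\ve^{-N}\sigma^{n/2}\le\rho$. Let
$V,P,a,b$ be the data of the expansion of $T_g$, and define $G:V\to V$ by
$Gz=\sum_i\langle b(f_i),z\rangle\,a(e_i)$. By \eqref{eq:exp}, our integral is
\begin{equation}\label{eq:G}
\sum_i\int f_i\cdot T_g^ne_i\,dm=\Tr(P^nG)+\Or(\rho).
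\end{equation}

We do not know that $G$ is close to the identity, but it can be removed from
the middle of a long product. Let $l=\lfloor n/2\rfloor$ and
$F=\psi(x_0)\vf(x_n)\prod_{j<n}g(x_j)$, with $\psi,\vf$ two fixed terms of our
sequence. Then $\int F\,d\nu=\langle b(\psi),P^na(\vf)\rangle+\Or(\rho)$, while
\[
\begin{split}
\int F\,d\nu_{\{l\},\ve}&=\sum_i\int\psi\cdot T_g^le_i\,dm
\int f_i\cdot T_g^{n-l}\vf\,dm\\
&=\langle b(\psi),P^lGP^{n-l}a(\vf)\rangle+\Or(\rho).
\end{split}
\]
Finitely many of the $a(\vf)$ span $V$, and finitely many of the $b(\psi)$
span $V'$. So \eqref{eq:kick} gives $P^lGP^{n-l}=P^n+\Or(n^2\rho^\gamma)$. It
remains to take the trace and use \eqref{eq:G}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Property {\bf (P2)} and Lemmas \ref{lem:simple}, \ref{lem:returns},
\ref{lem:trace} show that, in the range \eqref{eq:range},
\begin{equation}\label{eq:simple}
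\sum_{\substack{x\in\Fix T^n\\ \rho\text{-simple}}}g_n(x)w(x)
=\Tr P^n+\Or(n^4\rho^\gamma).
\end{equation}
The same holds for the weight $1$, with its own matrix.

Choose an integer $L_3$ with $\gamma L_3\ge L_2+1$, and let
$\delta\le\delta_0:=\delta_1/(2L_3)$. Let $\rho_0$ be the largest scale with
$20\rho_0\le e^{-\delta n}$. For $n$ large both $\rho_+=2\rho_0$ and
$\rho_-=\rho_0^{L_3}$ are in the range \eqref{eq:range}. The set
$\Fix_\delta T^n$ contains all the $\rho_+$-simple points of $\Fix T^n$, and
its other points are of two kinds.

Those that are $\rho_-$-simple have total weight $\Or(n^4\rho_0^\gamma)$. To
see this, subtract the formulae \eqref{eq:simple} for the weight $1$ at the
scales $\rho_-$ and $\rho_+$, and recall that $w>0$. Those that are not
$\rho_-$-simple have total weight at most
$C\rho_0^{-L_2}n^2\rho_-^\gamma\le Cn^2\rho_0$, by {\bf (P4)} and Lemma
\ref{lem:simple}. Thus
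\begin{equation}\label{eq:rest}
\sum_{\substack{x\in\Fix_\delta T^n\\ \text{not $\rho_+$-simple}}}w(x)
=\Or(n^4e^{-\gamma\delta n}),
\end{equation}
and \eqref{eq:main} follows with $c=\gamma/2$.

For every $n$, the closure of $\Fix_\delta T^n$ consists of points of least
period $n$. By {\bf (P1)} it is finite, so all the coefficients of
$d^{\,\delta}_{T,g}$ are defined. If $R_n$ denotes the error in
\eqref{eq:main}, then
\[
d^{\,\delta}_{T,g}(z)=\det(\Id-zP)\,\exp\Big[-\sum_{n\ge1}\frac{z^n}{n}R_n\Big].
\]
The second factor is holomorphic and does not vanish for $|z|<e^{c\delta}$.
Finally $e^{-c\delta}>\sigma$ if $\delta_1$ is small, so the eigenvalues of $P$
that produce zeros in this disk are resonances.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sum}]
By \eqref{eq:rest} it is enough to consider the measure
$\mu_1=\sum w(x)\delta_x$, where the sum is over the $\rho$-simple points of
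$\Fix T^n$ and $\rho=\rho_+$. Compare it with $\mu_2=J_\ve(T^nx,x)\,dm(x)$.
Both have bounded mass, by \eqref{eq:simple} and Lemma \ref{lem:trace}. By
{\bf (P2)} and Lemma \ref{lem:returns}, summing over the elements of our
partition,
\[
\sum_U|\mu_1(U)-\mu_2(U)|\le\rho^{3/4}+Cn^4\rho^\gamma .
\]
Hence $|\mu_1(\vf)-\mu_2(\vf)|\le C(\rho^{1/(4d)}+n^4\rho^\gamma)$ if
$|\vf|_{\mathrm{Lip}}\le1$. With an error $\Or(\rho)$ we may replace $\vf$ by
a function of $\Co^k$ norm $\Or(\rho^{-k})$. Then \eqref{eq:tensor} and
exponential mixing give
\[
\mu_2(\vf)=\iint J_\ve(x',x)\vf(x)\,dm(x')\,dm(x)+\Or(\rho^{-k}\ve^{-N}\sigma^n)
=\int\vf\,dm+\Or(\rho),
\]
provided $\delta$ is small. This proves the estimate. Applying it to
$\vf=\max\{s-\dist(\cdot,y),0\}$, we see that for $n$ large every ball of
radius $s=e^{-\kappa n/(d+2)}$ meets $\Fix_\delta T^n$.
\end{proof}

\begin{rem}
Randomness entered only through Proposition \ref{prop:typical}. The two
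theorems therefore hold for any individual $\Co^2$ volume preserving
diffeomorphism for which {\bf (P1)}--{\bf (P4)} can be verified.
\end{rem}

\begin{thebibliography}{99}
\bibitem{BT} V. Baladi, M. Tsujii, \emph{Dynamical determinants and spectrum
for hyperbolic diffeomorphisms}, Contemp. Math. {\bf 469} (2008), 29--68.
\bibitem{BR} S. Ben Ovadia, F. Rodriguez Hertz, \emph{Exponential volume
limits}, arXiv:2308.03910.
\bibitem{chaos} P. Cvitanovi\'c, R. Artuso, R. Mainieri, G. Tanner, G. Vattay,
\emph{Chaos: Classical and Quantum}, ChaosBook.org.
\bibitem{DKR} D. Dolgopyat, A. Kanigowski, F. Rodriguez Hertz,
\emph{Exponential mixing implies Bernoulli}, arXiv:2106.03147.
\bibitem{Go} L. Gossart, \emph{Flat traces for a random partially hyperbolic
map}, arXiv:2006.14753.
\bibitem{GL} S. Gou\"ezel, C. Liverani, \emph{Banach spaces adapted to Anosov
systems}, Ergodic Theory Dynam. Systems {\bf 26} (2006), 189--217.
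\bibitem{HO} J. H. Hannay, A. M. Ozorio de Almeida, \emph{Periodic orbits and
a correlation function for the semiclassical density of states}, J. Phys. A
{\bf 17} (1984), 3429--3440.
\bibitem{KH} V. Kaloshin, B. Hunt, \emph{Stretched exponential estimates on
growth of the number of periodic points for prevalent diffeomorphisms I},
Ann. of Math. {\bf 165} (2007), 89--170.
\bibitem{KN} G. Keller, T. Nowicki, \emph{Spectral theory, zeta functions and
the distribution of periodic points for Collet--Eckmann maps}, Comm. Math.
Phys. {\bf 149} (1992), 31--69.
\bibitem{Ki} A. Yu. Kitaev, \emph{Fredholm determinants for hyperbolic
diffeomorphisms of finite smoothness}, Nonlinearity {\bf 12} (1999), 141--179.
\bibitem{LiT} G. Liao, Y. Tong, \emph{Periodic orbit asymptotics and dynamical
zeta functions for smooth surface diffeomorphisms}, arXiv:2611.30294.
\bibitem{Li} C. Liverani, \emph{Fredholm determinants, Anosov maps and Ruelle
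resonances}, Discrete Contin. Dyn. Syst. {\bf 13} (2005), 1203--1215.
\bibitem{LT} C. Liverani, M. Tsujii, \emph{Zeta functions and dynamical
systems}, Nonlinearity {\bf 19} (2006), 2467--2473.
\bibitem{SW} M. Shub, A. Wilkinson, \emph{Pathological foliations and
removable zero exponents}, Invent. Math. {\bf 139} (2000), 495--508.
\bibitem{St} J. M. Steele, \emph{An Efron--Stein inequality for nonsymmetric
statistics}, Ann. Statist. {\bf 14} (1986), 753--758.
\bibitem{Ya} J. Yang, \emph{Geometrical and measure-theoretic structures of
maps with mostly expanding center}, arXiv:1904.10880.
\end{thebibliography}

\end{document}
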